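\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ov}{\overline}
\newcommand{\Ql}{\ov{\mathbb Q}_\ell}
\newcommand{\Fl}{\ov{\mathbb F}_\ell}
\newcommand{\FF}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\DD}{\mathbb D}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\trd}{\operatorname{trdeg}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\LG}{{}^LG}
\newcommand{\LM}{{}^LM}
\newcommand{\hG}{\widehat G}

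\title{Hecke Eigensheaves and Constant Terms for the Fargues--Scholze Correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $G$ be any quasi-split $p$-adic group. We show that every fibre of the Fargues--Scholze correspondence is the set of constituents of a Hecke eigensheaf on $\Bun_G$, with no genericity or supercuspidality hypothesis on the parameter. The main input is that each single geometric constant term functor detects the parameters factoring through its Levi subgroup. We prove this for compact sheaves, for integral $\ell$-adic parameters and for all mod $\ell$ parameters, at every $\ell\ne p$. Among the consequences are a conjecture of Hamann--Hansen--Scholze and Takaya, and the fact that a parameter is irreducible exactly when its packet is supercuspidal.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a quasi-split connected reductive group over a finite extension $F$ of $\mathbb Q_p$, and let $\ell\neq p$. Fargues and Scholze \cite{FS} attach a semisimple $L$-parameter
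\[\phi_\pi:W_F\to\LG(\Lambda),\qquad \Lambda=\Ql\text{ or }\Fl,\]
to every irreducible smooth $\Lambda$-representation $\pi$ of $G(F)$, or more generally of a $\sigma$-centralizer $G_b(F)$ with $b\in B(G)$. We write $\Pi_\phi(G_b)$ for the fibre over $\phi$. Their construction grew out of the prediction of Fargues \cite{Fa} that $L$-packets are the stalks of \emph{Hecke eigensheaves}. These are sheaves $\mc G$ on $\Bun_G$ with compatible isomorphisms $T_V\mc G\simeq\mc G\boxtimes(V\circ\phi)$.

For supercuspidal $\phi$ such sheaves come from the spectral action. Their stalks have been matched with classical packets for $\mathrm{GL}_n$ by Ansch\"utz--Le Bras \cite{AL}, for odd unramified unitary groups by Bertoloni Meli--Hamann--Nguyen \cite{BMHN}, and since then for other classical groups (see \cite{DHKZ,SW}). For other $\phi$, eigensheaves have been constructed under genericity hypotheses, for instance in \cite{Ham}. Our first main theorem makes no hypothesis on $G$, $p$ or $\phi$.

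\begin{theorem}\label{thm:eigen}
For every semisimple parameter $\phi:W_F\to\LG(\Ql)$ there is a Hecke eigensheaf $\mc G_\phi$ with eigenvalue $\phi$ such that, for every $b\in B(G)$, the irreducible subquotients of the cohomology of $\mc G_\phi|_{\Bun_G^b}$ are exactly the members of $\Pi_\phi(G_b)$.
\end{theorem}

There is an obvious candidate, namely the spectral action $k(\phi)\star A$ of the skyscraper sheaf at $\phi$ on a sheaf $A$ with parameter $\phi$. The problem is that it might be zero. Many points of the stack $\Par_G$ of $L$-parameters have semisimplification $\phi$, and nothing formal stops $A$ from being supported only at those with non-trivial monodromy. We show that this never happens for compact $A$ (Theorem \ref{thm:nakayama}).

The proof rests on our second main theorem. For a parabolic subgroup $P=MN$, let $\CT_P:D(\Bun_G)\to D(\Bun_M)$ be the geometric constant term functor of \cite{HHS,Tak}.

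\begin{theorem}\label{thm:CT}
Let $\Lambda$ be $\Ql$ or $\Fl$, let $A\in D(\Bun_G,\Lambda)$ be compact, and let $\phi$ be a parameter of $A$, assumed integral if $\Lambda=\Ql$. If $\phi$ factors through $\LM$, then $\CT_P(A)\ne0$ for every parabolic subgroup $P$ with Levi factor $M$.
\end{theorem}

Conversely, if $\CT_P(A)\neq0$ then some parameter of $A$ factors through $\LM$ (Lemma \ref{lem:filt}). Ordinary Jacquet modules have no such property, as supercuspidal unipotent representations show.

\begin{corollary}\label{cor:packets}
\begin{enumerate}
\item An object of $D(\Bun_G,\Ql)$ is killed by all proper constant terms if and only if it lies in the direct factor cut out by the irreducible parameters.
\item Let $\Lambda$ be $\Ql$ or $\Fl$, and suppose that some $\Pi_\phi(G_b)$ is non-empty. Then there are a Levi subgroup $M$ and a supercuspidal representation of $M(F)$ whose parameter is irreducible and induces $\phi$.
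\item For such $\phi$ the set $\Pi_\phi(G)$ is non-empty. It consists of supercuspidal representations if and only if $\phi$ is irreducible.
\end{enumerate}
\end{corollary}

Part (1) was conjectured by Hamann--Hansen--Scholze \cite[\S1.3]{HHS} and Takaya \cite{Tak}, who proved the ``if'' direction; Takaya also examined $\mathrm{GL}_n$ and $\mathrm{GSp}_4$. Part (3) is the analogue, for all groups and also modulo $\ell$, of the theorem of M{\oe}glin behind the case division in \cite[\S3]{BMHN}.

Here is the idea of the proof of Theorem \ref{thm:CT}. A parabolic reduction of a parameter gives a Pl\"ucker eigenvector $\kappa$ in a representation $V$ of $\LG$. Its power $\kappa^{\otimes d}$ defines a non-zero cohomology class, in a degree independent of $d$, on the space of modifications along the divisors of non-zero sections $a\in H^0(\mc O(d))$. We extend this space across $a=0$ by means of the Vinberg monoid. The new boundary contributes only through $\CT_P$, and the total space behaves like an affine variety. If $\CT_P(A)=0$, Artin vanishing then forces the cohomology into degrees $\ge d-c$, which is a contradiction for large $d$.

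Two further ingredients are needed. One is an Artin vanishing theorem for closed subspaces of perfectoid polydiscs; for rigid spaces, compare \cite{Han,BM}. The other is a local kernel, inserted at a single point of the curve, which keeps the class away from the most degenerate boundary strata.

The degeneration is modelled on that of Drinfeld--Gaitsgory \cite{DG}, studied further by Schieder \cite{Sc} and Chen \cite{Ch}. The local kernel comes from the Iwahori--Whittaker model of \cite{BGMRR}, and the construction of eigenvectors uses the method of Lafforgue--Zhu \cite{LZ}. No global input and no classical Langlands correspondence are used.

We comment on the limits of these results. We do not show that $\mc G_\phi$ is perverse or has admissible stalks, nor that every $\Pi_\phi(G)$ is non-empty. The integrality hypothesis in Theorem \ref{thm:CT} is there because the geometry is done modulo $\ell^n$. It is not needed in Theorem \ref{thm:eigen} or Corollary \ref{cor:packets}.

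In \S\ref{s:artin} we prove Artin vanishing, and in \S\ref{s:prelim} we collect facts on Hecke operators and parameters. The degeneration is studied in \S\ref{s:degen}. We prove Theorem \ref{thm:CT} in \S\ref{s:proof} and deduce the other results in \S\ref{s:apps}.

\section*{Conventions and Notations}

We take $\LG=\hG\rtimes Q$ with $Q$ finite. A parameter is \emph{irreducible} if it factors through no proper parabolic of $\LG$. It is \emph{integral} if the integral excursion operators take values in $\ov{\mathbb Z}_\ell$ on it. We write $D(\Bun_G,-)$ for the category $D_{\mathrm{lis}}$ of \cite{FS}, and $i_b$ for the inclusion of $\Bun_G^b$. The \emph{parameters of} $A$ are those of the irreducible subquotients of the cohomology of the $i_b^*A$. We put
\[\langle A',A\rangle=R\Gamma_c(\Bun_G,A'\otimes A).\]
For compact $A'$ this is $R\Hom(\DD_{\rm BZ}A',A)$ \cite[V.5, VII.7]{FS}.

Let $\mf p:\Bun_P\to\Bun_G$ and $\mf q:\Bun_P\to\Bun_M$ be the natural maps. We use the unnormalized functor $\CT_P=\mf q_!\mf p^*$, in the six-functor formalism of \cite{HHS}. The following results will be used freely.
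\begin{itemize}
\item[(F1)] Hecke operators preserve compact objects and universally locally acyclic (ULA) objects, and commute with excursion operators. For compact $A$, some open subgroup of wild inertia acts trivially on all $T_VA$ \cite[IX.2, IX.5]{FS}.
\item[(F2)] For compact $A$ over a noetherian ring, the excursion operators act through a finitely generated algebra. For $K$ open and pro-$p$, the module $H^*(i_b^*A)^K$ is finite over this algebra \cite{DHKM}.
\item[(F3)] The functors $\CT_P$ are transitive and commute with extension of scalars. For compact $A$, the restriction of $\CT_P(A)$ to each connected component of $\Bun_M$ is compact \cite[Theorem 1.2.1]{HHS}.
\end{itemize}

All geometry takes place over a complete algebraically closed field $C$ of characteristic $p$, with residue field $k$ and value group $\mathbb R_{>0}$. Extensions of $C$ are complete and algebraically closed. We write $\DD$ for Verdier duality, $\mc S_V$ for the Satake sheaf of $V$, and $\Delta(\mu)$ for the Weyl module of $\hG$ with highest weight $\mu$. Finally, $\FF$ is a finite field of characteristic $\ell$ containing the $p$-th roots of unity, and $\mc L(f)$ is the Artin--Schreier sheaf of a function $f$.

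\section{Artin Vanishing on Perfectoid Polydiscs}\label{s:artin}

\subsection{Translation invariant complexes}

\begin{lemma}\label{lem:transl}
Let $k'$ be an algebraically closed field of characteristic $p$, and let $\Psi\in D^b(\A^N_{k'},\FF)$. Suppose that $R\Gamma_c(\Psi\otimes\mc L(f))$ is finite-dimensional for every polynomial $f$ over every algebraically closed extension of $k'$. Then there are a split surjection of algebraic groups $q:\mathbb G_a^N\to\mathbb G_a^{N'}$ and a complex $\Psi_0$ on $\A^{N'}$ with the following properties.
\begin{enumerate}
\item The complex $q^*\Psi_0$ is a direct summand of $\Psi$, and $R\Gamma$ vanishes on a complement.
\item If $y$ is a geometric point and the translate $\tau_y^*\Psi$ is defined over an algebraically closed subfield $k_1\supset k'$, then $q(y)$ is defined over $k_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a geometric point $v$ a \emph{period} if $\tau_v^*\Psi\simeq\Psi$ after some field extension. This depends only on the underlying point of the scheme, and the periods form a group. Choose a period of maximal transcendence degree $h$ over $k'$. The difference of two independent copies of it is again a period, so its closure is a coset of a connected subgroup $H$ of dimension $h$. Every point of $H$ is a sum of two generic points, hence is a period. By maximality, every period is congruent modulo $H$ to a $k'$-point.

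Since $k'$ is perfect, we can choose additive coordinates in which $H=\A^h\times0$ \cite[Corollary B.1.12]{CGP}. Let $q$ be the second projection. In (2), $\sigma y-y$ is a period for every field automorphism $\sigma$ fixing $k_1$. Thus $\sigma q(y)-q(y)$ is always defined over $k'$, which forces $q(y)$ to be defined over $k_1$.

For (1), the Fourier transform $\widehat\Psi$ has finite-dimensional stalks. After a field extension, $\widehat\Psi\otimes\mc L(c\xi_i)\simeq\widehat\Psi$ for all $c\in k'$ and $i\le h$. At a point where $\xi_i$ is transcendental, the $\mc L(c\xi_i)$ give infinitely many distinct Galois characters. No non-zero finite-dimensional representation is fixed by twisting with all of them. Hence $\widehat\Psi$ is the direct sum of its restrictions to the fibres over the closed points of $\A^h$. Inverting the transform gives $\Psi=\bigoplus_{\xi\in k'^h}\mc L(\xi)\boxtimes\Psi_\xi$, and the terms with $\xi\ne0$ have no cohomology.
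\end{proof}

\subsection{The vanishing theorem}

Let $Z$ be a closed subspace of a closed perfectoid polydisc $B$ of dimension $N$ over $C$. For a point $x$ of $B$ with values in an extension of $C$, let $k(x)$ be the residue field of the completed algebraic closure of $C(x)$. Put $t(x)=\trd(k(x)/k)$.

\begin{definition}
A complex $\mc G\in D^b(Z,\FF)$ is \emph{semiperverse} if $\mc G_x\in D^{\le-t(x)}$ for all $x$. It is \emph{pro-ULA} if we can write $Z=\varprojlim Z_n$ such that
\begin{itemize}
\item the $Z_n$ are compactifiable spatial diamonds of finite $\mathrm{dim.trg}$ over $C$,
\item the transition maps are finite \'etale of $p$-power degree, and
\item $\mc G$ is pulled back from a complex on $Z_0$ which is ULA over $C$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:artin}
If $\mc G$ is semiperverse and pro-ULA, then $H^i(Z,\mc G)=0$ for $i>0$.
\end{theorem}

The same then holds when $Z$ is closed in a rational subset of $B$, since a rational subset is closed in a larger polydisc.

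\begin{proof}
We may assume that $B$ is a ball. For a closed ball $P\subset B_{C'}$ write $H^i(P)=H^i(Z_{C'}\cap P,\mc G)$. This is unchanged by enlarging $C'$ \cite[Theorem 19.5]{Sch}.

\emph{Step 1: nearby cycles.} Let $P$ have radius $r>0$, and let $k'$ be the residue field of $C'$. A centre of $P$, together with an element of $C$ of norm $r$, identifies the special fibre of $P$ with $\A^N_{k'}$. For large $n$, the coordinates vary by less than some $r_0<r$ along the fibres of $Z\to Z_n$, by quasi-compactness. Then $Z_{C'}\cap P$ descends to a quasi-compact open subspace $\mc X\subset Z_{n,C'}$. By Hensel's lemma, specialization descends to a morphism of sites $\mc X_{\text{\'et}}\to\A^N_{k',\text{\'et}}$. Let $\Psi$ be the direct image of $\mc G$ under it.

Since the covers have $p$-power degree, $\Psi$ is a direct summand of the usual nearby cycles on $P$ of the complex $\mc G$ on $Z$. It therefore commutes with extension of $C'$ \cite[\S4]{Ber}. By \cite[\S3.5]{Hub}, its stalk at a closed point $y$ is $R\Gamma(T_y,\mc G)$, where $T_y\subset\mc X$ is the closed set of points specializing to $y$. By the same reference $\Psi$ computes compactly supported cohomology, so the ULA property gives the hypothesis of Lemma \ref{lem:transl}.

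We claim that
\begin{equation}\label{eq:tube}
H^i(\Psi_y)\longrightarrow\prod_{P'}H^i(P')\quad\text{is injective,}
\end{equation}
where $P'$ runs over the balls of radius $<r$ in the residue class $y$. Indeed, $T_y$ is proper, so the dual of $H^i(T_y,\mc G)$ is $H^{-i}_{T_y}(\mc X,\DD\mc G)$. The complex $\DD\mc G$ is ULA, hence overconvergent \cite[IV.2]{FS}. It therefore has the same cohomology on $\mc X\setminus T_y$ as on the closure of this set. The complement of that closure is the increasing union of the $\mc X\cap P'$. So every class supported on $T_y$ comes from a class supported on the closure of some $\mc X\cap P'$. By duality, a non-zero class on $T_y$ is non-zero on some $\mc X\cap P'$, and it stays non-zero on the pro-$p$ cover.

\emph{Step 2: generic balls.} Call a ball $P$ over $C'$ \emph{$e$-generic} if
\[t(x)\ge e+\trd(k'k(x)/k')\]
for all points $x$ of $P$ in all extensions of $C'$. This property passes to smaller balls and to larger fields. The ball $B$ is $0$-generic, and no ball is $(N+1)$-generic. We prove, by descending induction on $e$, that $H^i(P)=0$ if $P$ is $e$-generic and $i>-e$.

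\emph{Step 3: the induction.} Suppose that $0\ne\alpha\in H^i(P)$. We may assume that $C'$ is spherically complete. By continuity of cohomology, overconvergence and Zorn's lemma, there is a minimal closed ball of radius $r\geq0$ on which $\alpha$ is non-zero. Semiperversity excludes $r=0$. Replace $P$ by this ball, and take $n$ so large that $\alpha\in H^i(\A^N,\Psi)$. Let $q$ and $\Psi_0$ be as in Lemma \ref{lem:transl}.

Let $y\in\A^N(k'')$, where $k''$ is the residue field of an extension $C''$. Suppose that $q(y)$ has transcendence degree $e'\ge1$ over $k'$. If $x$ is any point in the residue class $y$, then $\tau_y^*\Psi$ is the complex obtained by using $x$ as the centre. It is therefore defined over $k(x)$, and so $q(y)$ is algebraic over $k'k(x)$. As $q(y)$ is defined over $k''$, we get
\[\trd(k'k(x)/k')\ge e'+\trd(k''k(x)/k'').\]
Thus all balls over $C''$ in the residue class $y$ are $(e+e')$-generic. By induction and \eqref{eq:tube}, $\Psi_y\in D^{\le-e-e'}$.

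It follows that $\Psi_0$ has stalks in degrees $\le-e-e'$ at all points of dimension $e'\ge1$. Artin's theorem for arbitrary torsion sheaves on an affine variety \cite[XIV, 3.1]{SGA4} gives $H^j(\A^{N'},\mc H^{i-j}\Psi_0)=0$ for $j>0$. Hence $\alpha$ is non-zero in the stalk of $\Psi$ at some closed point. By \eqref{eq:tube} it is non-zero on a smaller ball, a contradiction.
\end{proof}

\subsection{Removing subsets}

\begin{corollary}\label{cor:artin}
Let $B=B_1\times B_2\times B_3$ be a product of polydiscs, and let $\Xi\subset B_1(C)$ be compact. Let $Z\subset B$ be closed, and let $j:Z^\circ\to Z$ be the complement of the preimage of $\Xi$. Let $\mc G$ be a semiperverse complex on $Z^\circ$ which is pro-ULA on every quasi-compact open subspace. Then, for every quasi-compact open $O\subset B_3$,
\[R\Gamma(B_1\times B_2\times O,j_!\mc G)\in D^{\le\dim B_3+1}.\]
\end{corollary}
\begin{proof}
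The spectral space $|O|$ has cohomological dimension at most $\dim B_3$ and a basis of rational subsets. So it suffices to prove the bound $\le1$ when $O$ is rational.

Let $\Xi_m$ be the projection of $\Xi$ to the first $m$ coordinates, and let $Y_m\subset B_1$ be its preimage. Filter $j_!\mc G$ by its restrictions to the sets $Y_{m-1}\setminus Y_m$. The cohomology of the $m$-th piece can be bounded stalk by stalk over the profinite set $\Xi_{m-1}$. Over a point $s\in\Xi_{m-1}$, we are extending by zero across a compact set $\Xi_s$ of values of the $m$-th coordinate.

Remove from the $m$-th disc the finitely many open discs of radius $\epsilon$ meeting $\Xi_s$, and call the result $D_\epsilon$. Let $D'_\epsilon\subset D_\epsilon$ be the part lying in the corresponding closed discs. The stalk at $s$ is the colimit, as $\epsilon\to0$, of the fibres of the restriction maps from the cohomology over $\{s\}\times D_\epsilon$ to that over $\{s\}\times D'_\epsilon$. Both spaces are decreasing intersections of rational subsets avoiding $\Xi$. By Theorem \ref{thm:artin}, both cohomologies lie in $D^{\le0}$.
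\end{proof}

\section{Hecke Operators and Parabolic Subgroups}\label{s:prelim}

\subsection{A local kernel}

Fix a norm on the cocharacter lattice.

\begin{lemma}\label{lem:kernel}
There are a constant $c_1$ and a bounded ULA complex $\mc K$ on the local Hecke stack at a $C$-point of $\Div^1$, with coefficients in a finite extension of $\mathbb Z_\ell$, such that:
\begin{enumerate}
\item $\mc K\otimes\Ql$ and $\mc K\otimes\Fl$ are non-zero;
\item for all dominant $\mu,\nu$ with $|\nu-\mu|>c_1$, the stalk of $\mc K*\mc S_{\Delta(\mu)}$ at $\nu$ vanishes.
\end{enumerate}
\end{lemma}

Applying inversion gives a kernel for the other order of convolution.

\begin{proof}
By \cite[Corollary VI.6.7]{FS} we may work on the Witt vector affine Grassmannian of the split form of $G$. Let $N_0$ be a maximal unipotent subgroup, with semi-infinite orbits $S_\nu$. Let $\mc L$ be the Whittaker local system of conductor zero. The geometric Casselman--Shalika formula \cite[Theorem 1.1]{ILZ} says that
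\begin{equation}\label{eq:CS}
R\Gamma_c(S_\nu,\mc S_{\Delta(\mu)}\otimes\mc L)[1/\ell]=0\qquad\text{for dominant }\nu\ne\mu.
\end{equation}

Let $J$ be the conjugate by $\varpi^{-\rho^\vee}$ of the pro-unipotent Iwahori subgroup, with its generic character. The orbits supporting $(J,\mc L^{-1})$-equivariant sheaves are the $O_\nu=J\varpi^\nu$ with $\nu$ dominant. These are affine spaces of dimension $\langle2\rho,\nu+\rho^\vee\rangle$, and $O_\nu\subset S_\nu$. Let $\mc W$ be the extension by zero of $\mc L^{-1}[\dim O_0]$ from $O_0$, and put $\mc F=\mc W*\mc S_{\Delta(\mu)}$. We claim that $\mc F$ is extended by zero from $O_\mu$ (compare \cite{BGMRR}).

The complex $\mc F$ is a $!$-direct image along an affine map, so it lies in ${}^pD^{\ge0}$. Computing $R\Gamma_c(S_\nu,\mc F\otimes\mc L)$ in two ways gives, up to Tate twist,
\[\mc F_{\varpi^\nu}\simeq R\Gamma_c(S_\nu,\mc S_{\Delta(\mu)}\otimes\mc L)[\dim O_\nu+\langle2\rho,\nu\rangle].\]
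By the dimension formula for the sets $S_\nu\cap\Gr_\eta$, this lies in degrees $\le-\dim O_\nu$. Hence $\mc F$ is perverse.

Since $\mc S_{\Delta(\mu)}$ is the perverse $!$-extension from $\Gr_\mu$, the stalk in degree $-\dim O_\nu$ is $H_c^{\rm top}(S_\nu\cap\Gr_\mu,\mc L)$. This module is free, because $\mc L$ has $p$-power order. By \eqref{eq:CS} it vanishes for $\nu\ne\mu$. So the map to $\mc F$ from the extension by zero of $\mc F|_{O_\mu}$ is a surjection of perverse sheaves. Its source is torsion-free, and by \eqref{eq:CS} its kernel is torsion. The claim follows.

Let $\mc K$ be the $!$-average of $\mc W$ over a large finite-dimensional quotient of $L^+G$. Its stalk at the base point shows (1). The stalks of $\mc K*\mc S_{\Delta(\mu)}$ vanish outside $L^+G\cdot J\varpi^\mu$, and $J$ is bounded. This gives (2).
\end{proof}

\subsection{Constant terms}

The next two lemmas are standard. Let $\iota:\LM\to\LG$ be the usual embedding, twisted by the unramified central cocycle which accounts for the square root of the modulus character.

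\begin{lemma}\label{lem:filt}
Let $V$ be a representation of $\LG^I$, and write $\iota^*V=\bigoplus V_\theta$ according to the characters of the diagonal torus $Z(\widehat M)^{Q,\circ}$. Then $\CT_P\circ T_V$ has a finite $W_F^I$-equivariant filtration, natural in $V$ and $I$, whose graded pieces are shifts of $T_{V_\theta}\circ\CT_P$. In particular, $\iota$ takes parameters of $\CT_P(A)$ to parameters of $A$ when $A$ is compact.
\end{lemma}
\begin{proof}
Pull the Hecke stack back to $\Bun_P$ and stratify it by semi-infinite orbits. On each stratum the $P$-reduction passes to the modified bundle. By base change and the projection formula, the stratum contributes $\CT_P$ followed by a Hecke operator for $M$, whose kernel is the corresponding component of the hyperbolic localization of $\mc S_V$. Hyperbolic localization is, up to shift, the symmetric monoidal functor $\iota^*$ \cite[VI.7.13, VI.9.6, IX.7]{FS}. The filtration is trivial for $V=\mathbf 1$, so naturality shows that $\CT_P$ intertwines excursion operators. The last assertion follows using (F2).
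\end{proof}

Let $\mc E_M$ be an $M$-bundle over a quasi-compact perfectoid space $T$. Let $\mc N$ be the twist of $N$ by $\mc E_M$, and put $\mf X(\mc E_M)=\Bun_P\times_{\Bun_M}T$. Fix $z\in\Div^1(C)$. Let $\mc E_M(e)$ be the modification of $\mc E_M$ at $z$ by the $e$-th power of a central cocharacter defining $P$. We choose the sign so that the corresponding group $\mc N_e$ contains $\mc N$.

\begin{lemma}\label{lem:unif}
For large $e$, the stack $\mf X(\mc E_M(e))$ is the classifying stack of an iterated extension of positive Banach--Colmez spaces, and all sheaves on it come from $T$. The map $\mf X(\mc E_M)\to\mf X(\mc E_M(e))$ is a fibration with fibre $\mc N_e(B^+_{{\rm dR},z})/\mc N(B^+_{{\rm dR},z})$. In particular, $\mf q^*$ is fully faithful after any base change.
\end{lemma}
\begin{proof}
For large $e$ the graded pieces of $\mc N_e$ have positive slopes, so we may apply \cite[V.2]{FS}. The description of the fibre is Beauville--Laszlo gluing, and the fibre is an iterated affine bundle.
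\end{proof}

\subsection{Parabolic reductions of parameters}

Let $W_0$ be one of the finitely generated dense subgroups of $W_F$ modulo an open subgroup of wild inertia used in \cite[VIII.1]{FS}. Let $I_0$ be its inertia subgroup. For a cocharacter $\mu$, let $P(\mu)$ and $U(\mu)$ be the associated parabolic subgroup and its unipotent radical.

\begin{lemma}\label{lem:red}
Let $\mathbf K$ be an algebraically closed field of characteristic $0$ or $\ell$, and let $\rho:W_0\to\LG(\mathbf K)$ be a parameter with semisimplification $\phi$. If a cocharacter $\mu$ of $\hG$ centralizes $\phi$, then a conjugate of $\rho$ factors through $P(\mu)$.
\end{lemma}
\begin{proof}
Let $S$ be a maximal torus of $Z_{\hG}(\phi)$. After conjugating, we may assume that $\mu\in X_*(S)$, and that $\rho(w)=u(w)\phi(w)$ with $u(w)\in U(\mu_0)$ for a generic $\mu_0\in X_*(S)$.

The Zariski closure of $\rho(I_0)$ has a finite characteristic subgroup $\Theta$, of order invertible in $\mathbf K$, with unipotent quotient. Conjugating by $U(\mu_0)$, we may assume that $\Theta$ centralizes $\mu_0$. Then $\rho(w)$ and $\phi(w)$ induce the same automorphism of $\Theta$. So $u(w)$ lies in the reductive group $H=Z_{\hG}(\Theta)^\circ$.

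We claim that $T_H=Z_H(S)$ is a torus. The parameter $\phi$ is irreducible in the centralizer of $S$. By the Borel--Tits theorem, it therefore normalizes no non-trivial connected unipotent subgroup of that centralizer. By Steinberg's theorem, Frobenius stabilizes a Borel subgroup of $Z_{T_H}(\phi(I_0))^\circ$. Hence this last group is a torus. In characteristic $0$ we have $\phi(I_0)=\Theta$, and the claim follows. In characteristic $\ell$, the cyclic $\ell$-group $\phi(I_0)/\Theta$ stabilizes a maximal unipotent subgroup of $T_H$. If that subgroup were non-trivial, its fixed points would have positive dimension. So the claim holds in this case too.

Thus $\phi(W_0)$ stabilizes the Borel pair $(T_H,H\cap P(\mu_0))$ of $H$. The unique dominant Weyl conjugate $\mu'$ of $\mu$ is then also centralized by $\phi$. Both $u(w)$ and $\phi(w)$ lie in $P(\mu')$.
\end{proof}

\section{Degenerating Hecke Operators}\label{s:degen}

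Let $R$ be a large enough finite extension of $\mathbb Z_\ell$, or a finite field $\FF$, and put $R_n=R/\ell^n$.

\subsection{The moduli spaces}

Fix a proper parabolic subgroup $P=MN$. Choose an $F$-rational cocharacter $\lambda$ in the coroot lattice, with centralizer $M$ and with negative weights on $N$. Let $V$ be the Weyl module whose Satake sheaf is the standard sheaf of the orbit of $\lambda(t)$. It extends to $\LG$.

Write $V_m$ for the Weyl module attached in the same way to $m\lambda$. Then $V_m$ is a saturated submodule of $V^{\otimes m}$ \cite[II.14.20]{Jan}. It contains $\kappa^{\otimes m}$ for every $\kappa$ in the orbit of a highest weight vector.

Choose irreducible $F$-representations $(\rho_i,E_i)$ of $G$ such that the highest weights of their geometric constituents generate the monoid of dominant weights. We take $E_1$ to have highest weight $2\rho$. Let $-m_i$ be the lowest weight of $\lambda$ on $E_i$, and let $E_i^{\rm low}$ be the corresponding weight space. The stabilizer of $E_1^{\rm low}$ is $P$.

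Let $\ov Y\subset\A^1\times\prod\mathrm{End}(E_i)$ be the closure of the set of points $(a,(a^{m_i}\rho_i(g))_i)$ with $a\neq0$ and $g\in G$. It is the pullback of the Vinberg monoid along $\lambda$. It has an action of $G\times G\times\mathbb G_m$ and a section
\[s(a)=(a,(a^{m_i}\rho_i(\lambda(a)))_i).\]
Let $Y\subset\ov Y$ be the non-degenerate locus, where the endomorphisms are non-zero on all geometric constituents. By \cite[\S2.4, Appendix D]{DG}, $Y=(G\times G\times\A^1)/\widetilde G$, where the stabilizer $\widetilde G$ of $s$ is smooth over $\A^1$.

Fix two distinct points $\infty,o\in\Div^1(C)$, an integer $d\ge1$, and a representation $U$ of $\hG$ which is finite free over $R$. Let $\Sigma:(\Div^1)^d\to\Div^d$ be the sum map. On the local Hecke stack along $D+\infty+o$, for $D\in\Div^d$, put
\[\mc S=\Sigma_*(\mc K_\infty*\mc S_{V^{\boxtimes d}}*\mc S_{U,o})\otimes R_n.\]
The convolution is ordered so that $\mc K$ acts first.

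Choose $c_0$ large in terms of $\mc K$, $c_1$ and the $E_i$, but independent of $d$ and $U$. Choose $c_U$ large in terms of $U$. Let $\mc Z$ be the stack of tuples $(\mc E,\mc E',a,(g_i))$, where $\mc E,\mc E'$ are $G$-bundles, $a\in H^0(\mc O(d))$, and
\[g_i:E_{i,\mc E'}\longrightarrow E_{i,\mc E}\otimes\mc O(m_id)(c_0\infty+c_Uo)\]
are maps such that $(a,(g_i))$ is a section of the twist of $\ov Y$ away from $\infty$ and $o$. Over $\Bun_G\times\Bun_G$, the stack $\mc Z$ is closed in a Banach--Colmez space.

On the open substack $\mc Z^\circ=\{a\ne0\}$, the $g_i$ amount to a modification of bundles along $\mathrm{div}(a)+\infty+o$. Thus $\mc Z^\circ/F^\times$ is a closed substack of the global Hecke stack, and it contains the support of $\mc S$.

Let $\Omega\subset\mc Z$ be the open substack on which every $g_i$ has valuation at most $c_0$ at $\infty$. This is a condition on jets of order $2c_0+1$. Write $j:\Omega^\circ\to\Omega$ for the locus $a\ne0$, and $\partial\Omega$ for its complement. In $A\boxtimes A'$, the sheaf $A$ is pulled back through $\mc E$ and $A'$ through $\mc E'$.

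\subsection{The lower bound}

\begin{proposition}\label{prop:bound}
Let $A,A'\in D(\Bun_G,R)$ be compact. There is a constant $c$, independent of $d$, $U$, $n$ and of finite extensions of $R$, such that
\begin{enumerate}
\item $\langle A',T_UA\rangle\otimes R_n\in D^{\ge-c}$;
\item $R\Gamma_c(\Omega,(A\boxtimes A')\otimes j_*\mc S)\in D^{\ge d-c}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We prove (2). The proof of (1) is the same, with $d=0$, $a=1$, no kernel $\mc K$, and $\mc Z$ in place of $\Omega$. By d\'evissage we may take coefficients in $\FF$. Below, $c$ denotes various constants independent of $d$ and $U$.

\emph{Boxes.} Put $\mathbb B_m=B_{\rm dR}^+/t^m$, and let $\mathbf D=H^0(\mc O(1))$ be the open perfectoid disc. If $t_1,\dots,t_m$ are sections of $\mc O(1)$ with distinct zeros, then the products $\prod_{j\ne i}t_j$ define a surjection $\mc O(1)^m\to\mc O(m)$ with kernel $\mc O^{m-1}$. Hence $\mathbb B_m=\mathbf D^m/F^m$. A \emph{box} in a product of such spaces is the image of a closed polydisc. It is the quotient of that polydisc by a pro-$p$ group.

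\emph{Charts.} The existence of $c$ is preserved by cones, shifts and retracts. So we may take $A$ and $A'$ among the compact generators $f_!f^!\FF$ of \cite[V.4]{FS}, where $f:\widetilde{\mc M}_b/K\to\Bun_G$ and $K\subset G_b(F)$ is a small open subgroup.

By Lemma \ref{lem:unif} with $z=o$, there is a $K$-equivariant map to $\widetilde{\mc M}_b$ from a product of spaces $\mathbb B_m$, which is cohomologically smooth with homologically trivial fibres. Embed $G_b$ in a matrix algebra, and multiply this product by the image of a small open polydisc around the identity matrix. Call the result $S$. Then $K$ acts freely on $S$, and $A=p_!p^!\FF$ for the cohomologically smooth map $p:S/K\to\Bun_G$. The space $S$ is partially proper and is an increasing union of boxes. Over $S$, the bundle $\mc E$ is trivialized near $\infty$.

Choose $S'$ and $K'$ in the same way for $A'$. Put $\Gamma=K\times K'$, and let $\mc Y$ be the pullback of $\mc Z$ to $S\times S'$. By smooth base change we must bound $R\Gamma_c(\Omega_{\mc Y}/\Gamma,j_*\mc S)$, where we absorb the invertible dualizing sheaves of the charts into $\mc S$.

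\emph{Embedding.} If $\mc V(-m\infty)$ has negative slopes, then $H^0(\mc V)\to\mc V/t_\infty^m$ is a closed immersion. Indeed, it is the kernel of a map to a negative Banach--Colmez space, and such a space is separated. Taking high order jets of $a$ and of the $g_i$ thus embeds $\mc Y$ as a closed subspace of the product of $S\times S'$ with spaces $\mathbb B_m$. We add one last factor, recording the jets that define $\Omega$. Its dimension does not depend on $d$ or $U$.

Let $\mc U\subset\Omega_{\mc Y}$ be cut out by a box and by a quasi-compact open subset of the last factor. These sets exhaust $\Omega_{\mc Y}$, and each is stable under an open subgroup $\Gamma'\subset\Gamma$. Let $\widetilde{\mc U}$ be the preimage of $\mc U$ in the polydisc. There the condition $a=0$ says that the coordinates lying over the jet of $a$ belong to a compact subgroup of some $F^m$. So we are in the setting of Corollary \ref{cor:artin}, and we check its hypotheses for $\DD\mc S$.

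\emph{Hypotheses.} The convolution defining $\mc S$ is ULA over $(\Div^1)^d$, which is cohomologically smooth, and $\Sigma$ is proper. So $\mc S$ and $\DD\mc S$ are ULA over $C$ on $\mc Y^\circ/\Gamma$ \cite[IV.2]{FS}. A quasi-compact open subspace of $\widetilde{\mc U}^\circ$ is the limit of its quotients by small groups of translations. Each quotient is \'etale over $\mc Y^\circ$, and so descends modulo a small open subgroup of $\Gamma$. Hence $\DD\mc S$ is pro-ULA.

Let $x$ be a point of $\widetilde{\mc U}^\circ$ whose modification lies in a product of Schubert cells of total dimension $\delta$. Relative perversity gives $(\DD\mc S)_x\in D^{\le-2d-\delta+c}$. Up to locally profinite ambiguity, $x$ is determined by
\begin{itemize}
\item a point of $S\times S'$,
\item $d$ sections of $\mc O(1)$ with product $a$,
\item a point of the product of cells, and
\item an isomorphism between the modified bundle and the bundle given by $S$.
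\end{itemize}
The cells are iterated affine bundles over flag varieties, and the automorphism groups occurring over $S$ have bounded dimension. Therefore $t(x)\le d+\delta+c$. So $\DD\mc S[-d+c]$ is semiperverse for a suitable $c$.

\emph{Conclusion.} Corollary \ref{cor:artin} gives $R\Gamma(\widetilde{\mc U},j_!\DD\mc S)\in D^{\le-d+c}$. The same bound holds for the direct summand $R\Gamma(\mc U/\Gamma',j_!\DD\mc S)$. The closure $W$ of $\mc U/\Gamma'$ is proper, and $\mc S=\DD\DD\mc S$. Hence
\[R\Gamma_W(\Omega_{\mc Y}/\Gamma',j_*\mc S)=R\Gamma(W,j_!\DD\mc S)^\vee\in D^{\ge d-c}.\]
Every compactly supported class on $\Omega_{\mc Y}/\Gamma$ pulls back to a class supported on some $W$. This pullback is injective because $\Gamma$ is pro-$p$.
\end{proof}

\subsection{The boundary}

\begin{proposition}\label{prop:boundary}
Let $A,A'\in D(\Bun_G,R)$ be compact, and suppose that $\CT_P(A)\otimes\mathrm{Frac}(R)=0$. For fixed $d$ and $U$, the groups $H^*_c(\partial\Omega,(A\boxtimes A')\otimes j_*\mc S)$ are killed by a non-zero element of $R$ independent of $n$.
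\end{proposition}
\begin{proof}
\emph{Strata.} At a geometric point of $\partial\Omega$ all the $g_i$ are non-zero. The curve stays integral after a finite extension of $F$, so all their geometric components are non-zero. Thus the section lies generically in the orbit of $s(0)$.

Put $r=\dim E_1^{\rm low}$. Then $\wedge^rg_1$ has generic rank one. We stratify $\partial\Omega$ by the degree of its divisor of zeros. The space of divisors of degree $e$ on which $\wedge^rg_1$ vanishes is proper over $\partial\Omega$. So the strata are locally closed. Over the stratum of degree $e$ this space maps bijectively on geometric points, hence isomorphically \cite[Lemma 12.5]{Sch}.

On a stratum $\partial$ we may therefore divide $\wedge^rg_1$ by its divisor. Its image is then a line subbundle, which defines a $P$-reduction of $\mc E$. Every $g_i$ factors through the twist of $E_i^{\rm low}$, on which $N$ acts trivially. Hence
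\[\partial=\Bun_P\times_{\Bun_M}\mc B,\]
where $\mc B$ classifies $\mc E_M$, $\mc E'$ and the maps $g_i$ into the twists of $E_i^{\rm low}$ by $\mc E_M$. Write $\mf q:\partial\to\mc B$ for the projection.

Over the quasi-compact support of $A\boxtimes A'$, the twists of the $E_i^{\rm low}$ have bounded degree. Indeed, they are subbundles of bundles in a bounded family, and generically they are quotients of bundles in a bounded family. So only finitely many strata and finitely many components of $\Bun_M$ occur.

We will show that $j_*\mc S|_\partial=\mf q^*\mc T$ for some $\mc T$. By the projection formula, the contribution of $\partial$ is then
\[R\Gamma_c(\mc B,\mc T\otimes(\CT_P(A)\boxtimes A')).\]
By (F3), a non-zero element of $R$ kills the identity of $\CT_P(A)$ on the relevant components. This will prove the proposition.

\emph{Localization.} By Lemma \ref{lem:unif}, being a pullback along $\mf q$ is stable under cones. It can be checked over geometric points of $\mc B$, because the left adjoint of $\mf q^*$ commutes with base change. Fix a geometric point $T\to\mc B$. Choose $d+1$ points of $\Div^1(C)\setminus\{\infty,o\}$ at which the corresponding sections lie in $Y$.

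A non-zero $a$ cannot vanish at all of these points. So $j_*\mc S$ is a finite extension of shifts of complexes $\mc F=j'_*j'^*\mc S$, where $j'$ is the inclusion of the locus on which $a$ is non-zero at a given non-empty set of these points. It suffices to treat one such $\mc F$. Let $z$ be a point of the given set.

\emph{Equivariance.} Let $\Omega^z\subset\Omega$ be the open substack on which the section lies in $Y$ at $z$. Let $u:\widehat\Omega\to\Omega^z$ classify trivializations of $\mc E$ and $\mc E'$ on the formal disc at $z$ in which the section equals $s(a)$. This is a torsor under the positive loop group of $a^*\widetilde G$. It is the limit of the jet torsors $\Omega_m\to\Omega^z$, which are cohomologically smooth.

The element $\lambda(t_z)$ commutes with $s(a)$. Regluing both bundles by a power of $\lambda(t_z)$ therefore defines an automorphism $\vartheta$ of $\widehat\Omega$ which preserves $a$. Where $a(z)\ne0$, it commutes with the map to the local Hecke stack, and so it preserves $\mc S$.

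For $m'\gg m$, both $\vartheta$ and $\vartheta^{-1}$ induce maps $\Omega_{m'}\to\Omega_m$. By smooth base change, the formation of $\mc F$ commutes with pullback to each $\Omega_m$. So the base change morphisms for these two maps give morphisms $\vartheta^*u^*\mc F\rightleftarrows u^*\mc F$. Their composites are base change morphisms for smooth projections, hence are isomorphisms. Thus $u^*\mc F\simeq\vartheta^*u^*\mc F$.

\emph{Descent.} The fibre of $\mf q$ over $T$ is $\mf X(\mc E_M)$. Trivialize $\mc E_M$ and $\mc E'$ at $z$ so that the section is $s(0)$. Lifting the trivialization from $\mc E_M$ to the $P$-bundle defines an $L^+N$-torsor $\widehat{\mf X}\to\mf X(\mc E_M)$ with a map to $\widehat\Omega$. For a suitable power of $\lambda(t_z)$, the restriction of $u\circ\vartheta$ to $\widehat{\mf X}$ factors through $\mf X(\mc E_M(e))$ with $e$ large. By Lemma \ref{lem:unif}, $\mc F|_{\widehat{\mf X}}$ then comes from $T$. Pullback along an $L^+N$-torsor is fully faithful \cite[VI.4]{FS}, so $\mc F|_{\mf X(\mc E_M)}$ also comes from $T$.
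\end{proof}

\section{Proof of Theorem \ref{thm:CT}}\label{s:proof}

We may assume that $P\ne G$. Suppose that $\CT_P(A)=0$.

\subsection{An integral model}

The object $A\oplus A[1]$ descends to a compact object over a ring $R$ as in \S\ref{s:degen}, which is a finite field if $\Lambda=\Fl$. Enlarge $R$ so that it contains the values of the excursion operators on $\phi$, and the values of all one-dimensional constituents of $V\circ\phi$. This is where integrality is used.

Take the Koszul complex of this object on generators of the ideal of $\phi$ in the excursion algebra. By (F2) and Nakayama's lemma, we obtain a compact ULA object over $R$, again called $A$, such that $A\otimes\Lambda$ is non-zero, has the single parameter $\phi$, and is killed by $\CT_P$.

Put $A'=\DD_{\rm BZ}A$, and let $A_1=T_{\mc K}A$ be the Hecke transform of $A$ by $\mc K$. It is a finite extension of shifts of ordinary Hecke transforms. So it is compact and ULA, with no parameter other than $\phi$.

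\subsection{Construction of eigenvectors}\label{ss:eigenvector}

In this subsection the coefficients are $\Lambda$. For $A_2\in\{A,A_1\}$ put
\[\mc M(A_2)=\colim_{U\subset\mc O(\hG)}\langle A',T_UA_2\rangle,\]
where $U$ runs over the finite-dimensional subrepresentations. For every representation $V'$, the tensor identity gives
\begin{equation}\label{eq:tensor}
\colim_U\langle A',T_{U\otimes V'}A_2\rangle\simeq\mc M(A_2)\otimes V'.
\end{equation}

By Proposition \ref{prop:bound}(1), the perfect complexes $\langle A',T_UA_2\rangle$ are bounded below uniformly in all representations $U$. Taking an injective resolution of $U$, we deduce that if $\mc M(A_2)\in D^{\ge m}$, then $\langle A',T_UA_2\rangle\in D^{\ge m}$ for all $U$. Since $\langle A',A\rangle\ne0$, it follows that $\mc M(A)\ne0$.

By \eqref{eq:tensor}, the lowest cohomology of $\mc M(A_1)$ is that of $\mc M(A)$, tensored with the representation given by the lowest perverse cohomology of $\mc K\otimes\Lambda$. So $\mc M(A_1)\ne0$. Let $m$ be its lowest non-zero degree, and put $\mc H=H^m\mc M(A_1)$. Then all $\langle A',T_UA_1\rangle$ lie in $D^{\ge m}$, and the functor
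\[h(U)=H^m\langle A',T_UA_1\rangle\]
is left exact.

\begin{lemma}\label{lem:eigenvector}
There is a one-dimensional constituent $\chi$ of $V\circ\phi$ with the following property. For every $d\ge1$ there are a representation $U$, defined over $\mathbb Z_\ell$, and a non-zero element
\[v\in h(U\otimes V_d)\subset h(U\otimes V^{\otimes d})\]
on which $W_F^d$ acts by $\chi^{\boxtimes d}$.
\end{lemma}
\begin{proof}
Choose $W_0$ using (F1). Through \eqref{eq:tensor}, each $w\in W_0$ acts on $\mc H\otimes V'$, naturally in the representation $V'$ of $\LG$ and compatibly with tensor products. As in \cite{LZ}, the matrix coefficients of these operators generate a commutative algebra $\mc A\subset\mathrm{End}(\mc H)$. They define a homomorphism $\rho:W_0\to\LG(\mc A)$, and $W_0^d$ acts on $\mc H\otimes V^{\otimes d}$ through $\rho$.

The algebra $\mc A$ is finitely generated. So $\mc H$ contains a submodule $\mc A/\mf r$ with $\mf r$ prime. Let $\mathbf K$ be an algebraic closure of the fraction field of $\mc A/\mf r$. The invariant functions of $\rho$ act on $\mc H$ as excursion operators, so $\rho_{\mathbf K}$ has semisimplification $\phi$.

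By Lemma \ref{lem:red}, $\rho_{\mathbf K}$ has a reduction to the dual of every parabolic with Levi factor $M$. Hence it has an eigenvector $\kappa\in V_{\mathbf K}$ in the orbit of a highest weight vector. By the Brauer--Nesbitt theorem, the eigenvalue is a constituent $\chi$ of $V\circ\phi$.

The linear equations saying that a vector of $V_d$ is a $\chi^{\boxtimes d}$-eigenvector for $W_0^d$ have the non-zero solution $\kappa^{\otimes d}$ over $\mathbf K$. So they have a non-zero solution in $\mc A/\mf r\otimes V_d\subset\mc H\otimes V_d$. This solution lies in $h(U\otimes V_d)$ for some $U$. By continuity it is an eigenvector for $W_F^d$.
\end{proof}

\subsection{The contradiction}

Let $c$ be as in Proposition \ref{prop:bound}(2). Fix $d>m+c+1$ with $d\geq1$, and then take $U$ and $v$ as in Lemma \ref{lem:eigenvector}. This order of choices is allowed because $c$ does not depend on $U$.

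Call a sequence of modules or sheaves indexed by $n$ \emph{negligible} if one non-zero element of $R$ kills all its terms. We work modulo negligible sequences.

By Lubin--Tate theory, $\chi^{\boxtimes d}$ descends to a local system $\mc L_\chi$ on $\Div^d$. It is attached to the $F^\times$-torsor $H^0(\mc O(d))\setminus0\to\Div^d$ and a character of $F^\times$. For a sheaf $\mc T$ on $\mc Z^\circ/F^\times$, put
\[\mathbf H(\mc T)=H^m_c(\mc Z^\circ/F^\times,(A\boxtimes A')\otimes\mc T\otimes\mc L_\chi^{-1}).\]
Write $\mc T_\Omega$ for the extension by zero of the restriction of $\mc T$ to $\Omega^\circ/F^\times$.

\emph{The sequence $\mathbf H(\mc S_\Omega)$ is negligible.} By Propositions \ref{prop:bound} and \ref{prop:boundary}, $H^i_c(\Omega^\circ,(A\boxtimes A')\otimes\mc S)$ is negligible for $i<d-c$. Passing to the quotient by $F^\times$ amounts to taking twisted $F^\times$-homology. Up to bounded torsion this has homological dimension one. As $m<d-c-1$, the assertion follows.

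\emph{A subsheaf supported on $\Omega$.} For $I\subset\{1,\dots,d\}$, restrict $\mc S_{V^{\boxtimes d}}\otimes R_n$ to the closed locus where the legs in $I$ equal $\infty$, and project it there along $V^{\otimes I}\to V^{\otimes I}/V_{|I|}$. Let $\mc P$ be the common kernel of these maps in the relative perverse $t$-structure \cite[VI.7]{FS}. At a point where exactly the legs in $I$ equal $\infty$, the fibre of $\mc P$ is the Satake sheaf of $V_{|I|}$ at $\infty$ and of $V$ at the other legs. Put
\[\mc S'=\Sigma_*(\mc K_\infty*\mc P*\mc S_{U,o}).\]

By Lemma \ref{lem:kernel}, the stalks of $\mc S'$ vanish unless the relative position at $\infty$ is within $c_1$ of that of $\lambda(t)^e$, where $e$ is the valuation of $a$ at $\infty$. In that case $g_i=a^{m_i}\rho_i(g)$ has valuation at most $c_0$. Therefore $\mc S'=\mc S'_\Omega$. The map $\mc S'\to\mc S$ thus factors through $\mc S_\Omega$, and
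\begin{equation}\label{eq:final}
\mathbf H(\mc S')\longrightarrow\mathbf H(\mc S)
\end{equation}
has negligible image.

\emph{The class of $v$.} The map \eqref{eq:final} is obtained by applying $H^m((\Div^1)^d_C,-)$ to a map of complexes $\mc F'\to\mc F$. At a point where exactly $e$ legs equal $\infty$, the map on stalks is
\[\langle A',T_{U\otimes V_e\otimes V^{\otimes(d-e)}}A_1\rangle\otimes R_n\longrightarrow\langle A',T_{U\otimes V^{\otimes d}}A_1\rangle\otimes R_n.\]
Only finitely many perfect $R$-complexes occur here. So, modulo negligible sequences, \S\ref{ss:eigenvector} shows that $\mc F'$ and $\mc F$ lie in degrees $\ge m$, and that $\mc H^m\mc F'$ is a subsheaf of $\mc H^m\mc F$. The latter is the local system given by a lattice in $h(U\otimes V^{\otimes d})\otimes(\chi^{-1})^{\boxtimes d}$, reduced modulo $\ell^n$.

A multiple of $v$ defines a non-negligible sequence of global sections of $\mc H^m\mc F$. Since $V_d\subset V_e\otimes V^{\otimes(d-e)}$ for every choice of $e$ factors, all germs of these sections lie in $\mc H^m\mc F'$. So they give a non-negligible sequence in the image of \eqref{eq:final}. This contradiction proves Theorem \ref{thm:CT}.\qed

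\section{Applications}\label{s:apps}

\subsection{Supercuspidal packets}

\begin{proof}[Proof of Corollary \ref{cor:packets}]
(1) The ``if'' direction is proved in \cite{HHS,Tak}. By \cite[Theorems 1.2.1 and 1.3.2]{HHS}, the objects killed by all proper constant terms form a direct factor of $D(\Bun_G,\Ql)$. They are extended by zero from supercuspidal Bernstein blocks on basic strata. Since blocks are indecomposable, this factor is a product of blocks.

Each of these blocks contains an irreducible $\pi$ with central character of finite order. Such a $\pi$ has an invariant lattice, so $\phi_\pi$ is integral. By Theorem \ref{thm:CT}, $\phi_\pi$ is irreducible. The same holds for the unramified twists of $\pi$, that is, for the whole block.

(2) By (F2), a Koszul complex on a compact generator gives a compact $A\ne0$ with the single parameter $\phi$. Let $P=MN$ be minimal with $\CT_P(A)\ne0$, allowing $P=G$. Let $A_M$ be a non-zero component of $\CT_P(A)$. It is compact and is killed by all proper constant terms for $M$. Its parameters are irreducible, by (1) if $\Lambda=\Ql$ and by Theorem \ref{thm:CT} if $\Lambda=\Fl$. By Lemma \ref{lem:filt}, $\iota$ takes them to $\phi$.

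A suitable Hecke operator moves $A_M$ to a non-zero sheaf on the component of the trivial bundle. Since its parameters are irreducible, this sheaf is supported on $\Bun_M^1$ and has supercuspidal constituents \cite[IX.7]{FS}. An unramified twist of any constituent has the required property.

(3) Take a constituent of the normalized parabolic induction of the representation in (2). It lies in $\Pi_\phi(G)$, and it is not supercuspidal if $M\neq G$. Conversely, non-supercuspidal representations have reducible parameters \cite[IX.7.3]{FS}.
\end{proof}

\subsection{A Nakayama lemma for the spectral action}

From now on $\Lambda=\Ql$. We write $\star$ for the spectral action of quasi-coherent complexes on $\Par_G$ \cite[X.1]{FS}. Let $k(\phi)$ be the direct image of the structure sheaf under $\phi:\operatorname{Spec}\Ql\to\Par_G$.

\begin{theorem}\label{thm:nakayama}
If $A\ne0$ is compact and has the single parameter $\phi$, then $k(\phi)\star A\ne0$.
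\end{theorem}

Let $\Par_\phi\subset\Par_G$ be the locus of parameters with semisimplification $\phi$. Its unique closed point is $\phi$.

\begin{lemma}\label{lem:support}
Let $A$ be compact with the single parameter $\phi$. Let $E$ be a perfect complex whose support meets $\Par_\phi$ at most in $\phi$. Then $E\star A\ne0$ if and only if both $E|_\phi\ne0$ and $k(\phi)\star A\ne0$.
\end{lemma}
\begin{proof}
Let $\mathrm{Kos}$ be the Koszul complex on generators of the ideal of $\phi$ in the ring of functions on its connected component. These generators act nilpotently on $E\star A$. So $E\star A=0$ if and only if $(\mathrm{Kos}\otimes E)\star A=0$.

If $E|_\phi=0$, then $\mathrm{Kos}\otimes E=0$. In general $\mathrm{Kos}\otimes E$ is supported at $\phi$. The stabilizer of $\phi$ is reductive, so $\mathrm{Kos}\otimes E$ is a finite extension of shifts of summands of $k(\phi)$. This proves ``only if''. For ``if'', note that $E\otimes k(\phi)=E|_\phi\otimes k(\phi)$.
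\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nakayama}]
\emph{A complex which cuts out $\phi$.} Let $V$ now be a faithful representation of $\LG$, let $\mc V$ be the associated bundle on $\Par_G$, and put $\sigma=V\circ\phi$. Consider the perfect complex $E_1=R\Gamma(W_F,\sigma^\vee\otimes\mc V)$. It has Euler characteristic zero. By local duality, its even and odd cohomology at a point $x$ both have dimension
\[n(x)=\dim\Hom_{W_F}(\sigma,\mc V_x)+\dim\Hom_{W_F}(\mc V_x,\sigma(1)).\]
If $x\in\Par_\phi$ is not $\phi$, then $\mc V_x$ is not semisimple, and its semisimplification is $\sigma$. Hence $n(x)<n:=n(\phi)$.

The Schur functor of the $n\times n$ square partition kills a super vector space of dimension $(n'|n')$ exactly when $n'<n$. Let $E$ be its value on $E_1$. Then the support of $E$ meets $\Par_\phi$ exactly in $\phi$. By Lemma \ref{lem:support}, it suffices to prove that $E\star A\ne0$.

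\emph{Its constant terms.} Put $r=n^2$. The object $E\star A$ is cut out of
\[R\Gamma(W_F^r,(\sigma^\vee)^{\boxtimes r}\otimes T_{V^{\boxtimes r}}A)\]
by an idempotent of $\mathbb Q[S_r]$. Write $\iota^*E=\bigoplus E_\theta$ according to the characters of $Z(\widehat M)^{Q,\circ}$. By Lemma \ref{lem:filt}, $\CT_P(E\star A)$ has a finite filtration whose graded pieces are shifts of the $E_\theta\star\CT_P(A)$.

Choose $P$ minimal with $\CT_P(A)\ne0$. By Corollary \ref{cor:packets}(1), all parameters of $\CT_P(A)$ are irreducible. They lie in the finite set of parameters mapping to $\phi$, and each component of $\CT_P(A)$ decomposes as a direct sum accordingly. Fix a parameter $\phi_M$ which occurs, and let $A_M$ be the corresponding summand of $\CT_P(A)$.

The locus $\Par_{\phi_M}$ is a single point. So $k(\phi_M)$ kills no non-zero component of $A_M$, by Lemma \ref{lem:support} applied to the structure sheaf. By the same lemma, $E_\theta$ kills $A_M$ if $E_\theta|_{\phi_M}=0$, and otherwise it kills no non-zero component of $A_M$. The second case occurs for some $\theta$, since $E|_\phi\ne0$.

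\emph{The leading term.} Grade sheaves on $\Bun_M$ by their degree in the lattice $X^*(Z(\widehat M)^{Q,\circ})$, with signs chosen so that $E_\theta$ raises the degree by $\theta$. The sheaf $A$ has quasi-compact support. By Harder--Narasimhan theory, the degrees of the $P$-reductions of the bundles in its support lie in finitely many translates of a strictly convex cone. So there is an injective linear form $\xi$ on the lattice which attains a maximum on the set of degrees of $A_M$, say at $\nu$.

Let $\theta$ maximize $\xi$ among the characters with $E_\theta|_{\phi_M}\ne0$. In degree $\nu+\theta$, exactly one graded piece of the $\phi_M$-part of $\CT_P(E\star A)$ is non-zero. Hence $E\star A\ne0$.
\end{proof}

\subsection{Hecke eigensheaves}

\begin{proof}[Proof of Theorem \ref{thm:eigen}]
For any $A$, the projection formula makes $k(\phi)\star A$ a Hecke eigensheaf with eigenvalue $\phi$. The ideal of $\phi$ acts on it by zero, so it has no parameter other than $\phi$. Direct sums of eigensheaves are eigensheaves. It therefore suffices to realize each $\pi\in\Pi_\phi(G_b)$ in one of them.

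The Bernstein block of $\pi$ is the category of modules over an algebra $H$ which is finite over its noetherian centre. Let $\mf m$ be the maximal ideal of the centre which kills $\pi$. The Koszul complex of $H$ on generators of $\mf m$ is perfect, and it is unchanged by $\mf m$-adic completion. The projective cover of $\pi$ over the completion of $H$ therefore defines a direct summand $Q_\pi$ of this complex. It is perfect and has the single parameter $\phi$. For irreducible $\pi'$, we have $R\Hom(Q_\pi,\pi')\ne0$ exactly when $\pi'\simeq\pi$.

Let $A$ be the image of $Q_\pi$ under the left adjoint of $i_b^*$, which is fully faithful \cite[VII.7.2]{FS}. Then $A$ is compact and non-zero, with the single parameter $\phi$. By Theorem \ref{thm:nakayama}, $\mc G=k(\phi)\star A$ is non-zero.

Since $\mc G$ is the free module on $A$ over the algebra $k(\phi)$, the unit map $A\to\mc G$ is non-zero. Thus $\Hom(Q_\pi,i_b^*\mc G)\ne0$. As $Q_\pi$ is perfect, $R\Hom(Q_\pi,-)$ is non-zero on some finitely generated subrepresentation of some $H^j(i_b^*\mc G)$. This subrepresentation has finite length by (F2), so $\pi$ is one of its constituents.
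\end{proof}

\end{document}
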